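\documentclass[12pt,a4paper]{article}
\usepackage{amsmath, amssymb, amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheoremstyle{citing}{3pt}{3pt}{\itshape}{\parindent}{\bfseries}{.}{ }{\thmnote{#3}}
\theoremstyle{citing}
\newtheorem*{varthm}{}

\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\RP}{{\mathbb{R}\mathrm{P}}}
\newcommand{\CP}{{\mathbb{C}\mathrm{P}}}
\newcommand{\HP}{{\mathbb{H}\mathrm{P}}}
\newcommand{\tL}{\widetilde{\Lambda}}
\newcommand{\FF}{{\mathcal F}}
\newcommand{\GG}{{\mathcal G}}
\newcommand{\XX}{{\mathcal X}}
\newcommand{\DD}{{\mathcal D}}
\newcommand{\nn}{{\mathfrak n}}
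\newcommand{\pr}{\mathrm{pr}}
\newcommand{\hol}{\mathrm{hol}}

\begin{document}

\title{The homeomorphism type of a Zoll manifold\\ modelled on a complex projective space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $M$ be a closed Riemannian manifold of the homotopy type of $\CP^n$, all of whose geodesics are closed with the same least period. By equivariant Morse theory on the free loop space, we show that $M$ has the Pontryagin classes of $\CP^n$, and that it is homeomorphic to $\CP^n$. For $n=3$ it is diffeomorphic to $\CP^3$. This answers a question of Besse in dimension six, and up to homeomorphism in every dimension not divisible by four.
\end{abstract}

\section{Introduction}

A closed, connected Riemannian manifold is a \emph{Zoll manifold} if its unit speed geodesics are periodic, with one and the same least period. If they are also simple, it is an \emph{SC-manifold}. We know from Bott \cite{Bott54} and Samelson \cite{Samelson} that an SC-manifold has the integral cohomology ring of a compact symmetric space of rank one, called its model. Besse asked whether it is diffeomorphic to its model (\cite{Besse}, Question 7.72). A recent account of this question is in \cite{COS}, \S 3.1.

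If the model is a sphere or a real projective space, the homeomorphism type follows from the Bott--Samelson theorem and the Poincar\'e conjecture. If the model is $\CP^n$, the theorem gives the homotopy type, and to our knowledge nothing more has been proved without extra assumptions on the metric. This leaves a lot of room. For each $n\geq 3$ there are infinitely many smooth manifolds which are homotopy equivalent to $\CP^n$, no two of them homeomorphic \cite{MY}, \cite{Hsiang}. We show that only the standard homeomorphism type occurs.

\begin{varthm}[Theorem \ref{th:main}]
Let $M$ be a Zoll manifold which is homotopy equivalent to $\CP^n$. Then $M$ is homeomorphic to $\CP^n$. It is PL homeomorphic to $\CP^n$ if $n\neq 2$, and diffeomorphic to $\CP^3$ if $n=3$.
\end{varthm}

It follows that the answer to Besse's question is yes in dimension six, and that it is yes up to homeomorphism whenever the dimension is not divisible by four. We do not determine the smooth structure for $n=2$ or $n\geq 4$, and we prove nothing about the quaternionic and Cayley models.

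Our starting point is a paper by B\"okstedt and Ottosen \cite{BO}. They identify the quotients of the energy filtration of the free loop space $\Lambda\CP^n$ as Thom spaces of bundles built from the tangent bundle, and show that these Thom spaces split off after a suspension. They then check the characteristic classes of the bundles against a purely homotopy theoretical calculation.

We use this idea in the opposite direction. The free loop space of a Zoll manifold is also built from Thom spaces made out of the tangent bundle, but it only depends on the homotopy type. So it should restrict the tangent bundle. To get more than the usual homotopy invariants, we keep track of the circle action. We only need the splitting for the Thom classes. On the universal cover of the loop space, each equivariant Thom class extends to a global class, and we find an explicit formula for it. We restrict the formula to the loops which are threefold iterates. This computes an equivariant Euler class, and the $3^r$-fold iterated geodesics give a congruence modulo $3^{r+1}$ for the Pontryagin classes. Since $r$ is arbitrary, the Pontryagin classes are determined.

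This is not quite enough, since there are also Kervaire invariants. We deal with them by cutting and rejoining a family of short loops.

Several other ingredients are borrowed. The decomposition of the index form of an iterate is due to Bott \cite{Bott56}. Equivariant perfectness of the energy, for reasons of parity, is found in Hingston \cite{Hingston} and in Radeschi and Wilking \cite{RW}. The use of deck transformations on the equivariant cohomology of the universal cover, and the shape of our formula, come from Givental \cite{Givental}. Our Euler classes are finite versions of a $3$-adic Gamma class, a class which Bai, Pomerleano and Seidel study in quantum cohomology \cite{BPS}. Cutting and rejoining loops while keeping track of their length is familiar from Goresky and Hingston \cite{GH}.

Section \ref{sec:surgery} contains what we need from surgery theory.

In section \ref{sec:Morse} we describe the negative bundles of a Zoll manifold, together with their circle actions.

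Section \ref{sec:Thom} is the heart of the paper. There we prove the formula for the Thom classes.

We compute the Pontryagin classes in section \ref{sec:Pontryagin}, and treat the Kervaire invariants in section \ref{sec:short}.

In section \ref{sec:main} we put the pieces together, and compare with earlier work.

\section{Background from surgery theory}
\label{sec:surgery}

Until section \ref{sec:main}, we let $M$ be a closed Riemannian manifold with a homotopy equivalence $h:M\to\CP^n$, where $n\geq 2$. Its tangent bundle is $\tau$. Let $L$ be the pullback of the tautological line bundle, and put $x=c_1(L)$. We choose a unitary connection on $L$, and write $\Pi_\gamma$ for parallel transport along a path $\gamma$.

A trivial real line bundle is denoted $\epsilon$. For a vector bundle $V$, we write $S(V)$ for the sphere bundle and $S^V=S(V\oplus\epsilon)$ for the fiberwise one point compactification. Cohomology has integer coefficients unless others are shown.

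\subsection{Homotopy complex projective spaces}

Let $f:X\to Y$ be a homotopy equivalence of closed manifolds. Up to homotopy, there is a unique stable fiber homotopy equivalence $S^{TX}\simeq f^*S^{TY}$ such that the induced map of Thom spectra $X^{-TX}\to Y^{-TY}$ preserves the Pontryagin--Thom classes in $\pi_0$ (\cite{Atiyah}, and \cite{Browder}, I.4). We call it the \emph{Atiyah equivalence}. Together with the virtual bundle $TX-f^*TY$ it defines the normal invariant $\nn(f)\in[X,G/O]$. Sign conventions will not matter. The normal invariant vanishes on any space over which the Atiyah equivalence is homotopic to a vector bundle isomorphism.

Here is Sullivan's classification. See \cite{Wall}, \S\S 13B and 14C, and \cite{RS}.

\begin{theorem}
\label{th:Sullivan}
Let $n\geq 3$, and let $s_{2k}$ be the surgery obstruction of the transverse preimage $h^{-1}(\CP^k)\to\CP^k$. If $s_{2k}=0$ for $1\leq k<n$, then $h$ is homotopic to a PL homeomorphism. When the cohomology rings of $M$ and $\CP^n$ are identified by $h$, one has
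\begin{align*}
8s_{2k}&=\langle \mathbf{L}(M)\mathbf{L}(\CP^n)^{-1}\mathbf{L}(\CP^k),[\CP^k]\rangle-1 &&\text{for $k$ even,}\\
s_{2k}&=\langle \mathbf{V}(\CP^k)^2\,\nn(h)^*\mathbf{K},[\CP^k]\rangle\in\ZZ/2 &&\text{for $k$ odd.}
\end{align*}
Here $\mathbf L$ is the Hirzebruch class, $\mathbf V$ is the Wu class, and $\mathbf K$ is a sum of universal classes of positive degree in $H^*(G/O;\ZZ/2)$.
\end{theorem}

\begin{corollary}
\label{cor:criterion}
Let $n\geq 3$. Assume that the total Pontryagin class of $M$ is $(1+x^2)^{n+1}$. Assume also that there is a map $\mu:\RP^{2n-2}\to M$ such that $\mu^*x$ is non-zero modulo $2$ and $\mu^*\nn(h)=0$. Then $M$ is PL homeomorphic to $\CP^n$.
\end{corollary}

\begin{proof}
The first assumption takes care of even $k$. The map $\mu$ is injective on mod $2$ cohomology in degrees up to $2n-2$. So $\nn(h)^*\mathbf K$ vanishes in these degrees, which takes care of odd $k$.
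\end{proof}

\subsection{The associated real projective space}

Put $\Sigma=S(L)$ and $P=\Sigma/\{\pm1\}$. The map $h$ is covered by a $U(1)$-equivariant homotopy equivalence $\tilde h:\Sigma\to S^{2n+1}$, and hence by a homotopy equivalence $\bar h:P\to\RP^{2n+1}$. Since $\bar h$ is induced from $h$ by pulling back a circle bundle, $\nn(\bar h)$ is the pullback of $\nn(h)$ to $P$. We write $\lambda$ for the line bundle of the double cover, both on $P$ and on real projective spaces.

We need an explicit collapse map for the diagonal of $\Sigma$. Let $a,a'\in\Sigma$ lie over $q,q'\in M$. The connection gives $T_a\Sigma=T_qM\oplus\RR$. Fix a radius smaller than the injectivity radius. If $q'$ lies in the open ball of this radius around $q$, define $\Phi(a,a')\in U(1)$ by $a'=\Phi(a,a')\Pi a$, where $\Pi$ is transport along the short geodesic. Put
\begin{equation}
\label{eq:collapse}
c(a,a')=\exp_q^{-1}(q')\wedge\Phi(a,a')\in S^{T_qM}\wedge S^{\RR}=S^{T_a\Sigma}.
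\end{equation}
Here the open ball is identified radially with $T_qM$, and $U(1)$ is identified with $S^{\RR}$ by $e^{i\phi}\mapsto\tan(\phi/2)$. For all other pairs put $c(a,a')=\infty$.

Each map $c(a,-)$ has degree $\pm1$, and $\Sigma$ is a homotopy sphere. So we have two fiber homotopy equivalences over $P$,
\[
S^{TP}\xleftarrow{\ c\ }(\Sigma\times\Sigma)/\{\pm1\}\xrightarrow{1\times\tilde h}(\Sigma\times S^{2n+1})/\{\pm1\}=S((2n+2)\lambda).
\]
Stereographic projection identifies the last bundle with $\bar h^*S^{T\RP^{2n+1}}$. Both maps take the section $a'=-a$ to the section at infinity. Let $\omega:S^{TP}\to S((2n+2)\lambda)$ be the resulting equivalence.

\begin{lemma}
\label{lemma:Atiyah}
The map $\omega$ stabilizes to the Atiyah equivalence of $\bar h$.
\end{lemma}

\begin{proof}
This is an instance of the homotopy invariance of the diagonal class, compare \cite{Crabb}. Let $\omega_0$ be the Atiyah equivalence, and lift it to $\Sigma$. The Pontryagin--Thom class in $\pi_0^{\ZZ/2}(\Sigma^{-T\Sigma})$ is the transfer of the class of $P$, so it is preserved by $(\tilde h,\omega_0)$.

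The composite of this class with the Thom diagonal is the coevaluation $S^0\to\Sigma^{-T\Sigma}\wedge\Sigma_+$ of equivariant Atiyah duality (\cite{LMS}, III.5). The evaluation $\Sigma^{-T\Sigma}\wedge\Sigma_+\to S^0$ is given by the collapse map $c$. A coevaluation determines the evaluation. Hence $(\tilde h,\omega_0)$ carries $c$ to the collapse map of the round sphere, which is stereographic projection.

As the action is free, this says that $\omega_0\circ c$ and $\omega\circ c$ are stably fiber homotopic. Their source has fiber $\Sigma_+$. Now $c$ is fiberwise equivalent to the quotient map $\Sigma_+\to\Sigma_+/\{-a\}_+$, and $\{-a\}_+$ is a fiberwise retract of $\Sigma_+$. So $c$ has a stable fiberwise right inverse, and $\omega_0\simeq\omega$.
\end{proof}

\section{Morse theory and geodesics on Zoll manifolds}
\label{sec:Morse}

From now on we assume that $M$ is a Zoll manifold, scaled so that the least period is $1$. The geodesic flow is then a free action of $\TT=\RR/\ZZ$ on the total space of $\pr:S(\tau)\to M$. Both $S(\tau)$ and the orbit space $N$ are closed, simply connected manifolds, and $\dim N=4n-2$.

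Let $\chi$ be the character $r\mapsto e^{2\pi ir}$ of $\TT$, and let $t\in H^2(B\TT)$ be its Chern class. The image of $t$ in $H^2_\TT(S(\tau))=H^2(N)$ is called $u$.

\subsection{The negative bundles}

Let $\Lambda$ be the space of $H^1$-loops $\RR/\ZZ\to M$. The group $\TT$ acts by rotation, and preserves the energy $E(\gamma)=\int_0^1|\gamma'|^2$. Put
\[
\Lambda^{<m}=\{E<m^2\},\qquad \Lambda^{\leq1}=\{E\leq1\}.
\]
Apart from the constant loops, the critical points form manifolds $C_m$ for $m\geq1$, where $C_m$ consists of the closed geodesics of length $m$. It is a copy of $S(\tau)$, on which $r\in\TT$ acts by the geodesic flow for time $mr$.

We see below that $C_m$ is non-degenerate. Let $\xi_m$ be its negative bundle, formed by the negative eigenspaces of the Jacobi operator. We use Morse theory in the following form (\cite{Klingenberg}, \S 2.4, and \cite{BO}, \S 3.1). The inclusion $M\subset\Lambda^{<1}$ is a homotopy equivalence. On small disks, the pointwise exponential map gives an equivariant map
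\begin{equation}
\label{eq:handle}
(D(\xi_m),S(\xi_m))\to(\Lambda^{<m+1},\Lambda^{<m}),
\end{equation}
and up to homotopy $\Lambda^{<m+1}$ is obtained by attaching this disk bundle to $\Lambda^{<m}$.

Let $\gamma_v$ be the geodesic with initial vector $v\in S(\tau)$. For $\theta\in\RR$, let $\XX_\theta(v)$ be the space of complex normal vector fields along $\gamma_v$ with $X(s+1)=e^{2\pi i\theta}X(s)$. It carries the Hermitian index form $I$, integrated over $[0,1]$. Let $W_\theta(v)$ be the sum of the negative eigenspaces of the Jacobi operator on $\XX_\theta(v)$. The fields on $[0,1]$ which vanish at both ends form a subspace $\DD(v)$ of codimension $2n-1$ in every $\XX_\theta(v)$.

The geodesic flow for time $1$ is the identity, so all normal Jacobi fields have period $1$. Thus the nullity of $I$ is $2n-1$ on $\DD(v)$, it is $4n-2$ on $\XX_0(v)$, and it is zero on $\XX_\theta(v)$ for $0<\theta<1$. A normal field of period $m$ is uniquely a sum of fields in $\XX_{j/m}(v)$ for $0\leq j<m$. It follows that $C_m$ is non-degenerate, and that
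\begin{equation}
\label{eq:Bott}
\xi_m\otimes\CC=W_0\oplus W_{1/m}\oplus\dots\oplus W_{(m-1)/m}.
\end{equation}

\begin{lemma}
\label{lemma:index}
The form $I$ has index $1$ on $\DD(v)$ and on $\XX_0(v)$. For $0<\theta<1$ we have $W_\theta\cong\pr^*\tau\otimes\CC$. The dimension of $\xi_m$ is $d_m=2n(m-1)+1$.
\end{lemma}

\begin{proof}
Let $k$ be the index on $\DD(v)$. It does not depend on $v$, since the nullity does not. The non-positive eigenspaces in $\DD(v)$ form the complexification of a real bundle $\eta\oplus\nu$. Here $\eta$ has dimension $k$, and $\nu$ consists of the normal Jacobi fields with $J(0)=0$. The map $J\mapsto J'(0)$ shows that $\nu\oplus\epsilon\cong\pr^*\tau$.

By intersecting with $\DD(v)$, we see that $\dim W_\theta\leq k+2n-1$. For $0<\theta<1$ the form is non-degenerate, so the projection to $W_\theta$ along the positive eigenspaces is injective on $(\eta\oplus\nu)\otimes\CC$. Hence it is an isomorphism. In the same way, index plus nullity on $\XX_0(v)$ is at most $(k+2n-1)+(2n-1)$. So $\dim W_0=k$, and $\xi_m$ has dimension $k+(m-1)(k+2n-1)$.

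If $k=0$, then $\Lambda^{<2}$ is disconnected, and so is $\Lambda$. If $k\geq2$, then $\Lambda$ is simply connected. But $\Lambda$ is connected with $\pi_1(\Lambda)\cong\pi_2(M)\cong\ZZ$. So $k=1$, and $\eta$ is trivial because $S(\tau)$ is simply connected.
\end{proof}

This agrees with the description of the negative bundles of $\CP^n$ in \cite{BO}. We need an equivariant version.

\begin{proposition}
\label{prop:W}
There is a complex vector bundle $W$ over $N$ with the following properties.
\begin{enumerate}
\item Its pullback to $S(\tau)$ is $\pr^*\tau\otimes\CC$.
\item $\overline W\cong W\otimes\chi$, where $\chi$ is considered as a line bundle over $N$.
\item For odd $m$, there is an isomorphism of real $\TT$-vector bundles over $C_m$
\[
\xi_m\cong(\xi_m)^{\ZZ/m}\oplus\bigoplus_{0<j<m/2}W\otimes\chi^j,
\]
where $W$ is pulled back along the orbit map $C_m\to N$.
\end{enumerate}
\end{proposition}

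\begin{proof}
Let $r\in\RR$ act on $W_\theta$ by $(r*X)(s)=e^{-2\pi i\theta r}X(s+r)$. This covers the geodesic flow, and $1$ acts trivially. So $W_\theta$ descends to $N$. For $0<\theta<1$ no eigenvalue passes through zero, and we get a vector bundle over $N\times(0,1)$. Its restrictions to the slices are all isomorphic to one bundle $W$. Property 1 is in lemma \ref{lemma:index}.

Complex conjugation maps $W_\theta$ to $W_{1-\theta}$, and $\overline{r*X}=e^{2\pi ir}(r*\overline X)$. This proves 2.

Over $C_m$, the element $r\in\TT$ acts on $W_{j/m}$ by translation by $mr$, that is by $X\mapsto e^{2\pi ijr}(mr)*X$. So $W_{j/m}\cong W\otimes\chi^j$. The summands $W_{j/m}$ and $W_{(m-j)/m}$ of (\ref{eq:Bott}) are conjugate, which gives 3.
\end{proof}

\begin{lemma}
\label{lemma:N}
The ring $H^*(N)$ is torsion free and concentrated in even degrees. It is generated by $u$ together with any class that pulls back to $\pr^*x$. There are no relations between these generators in degrees below $2n$, and $H^{2n}(N)$ has rank $n$. Furthermore,
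\[
H^*_\TT(C_m)=H^*(N)[t]/(mt-u).
\]
\end{lemma}

\begin{proof}
The Euler class of $\tau$ is non-zero. So $\pr^*$ is an isomorphism in degrees up to $2n-1$, and it is onto in all even degrees. The Gysin sequence of $S(\tau)\to N$ now shows that $H^*(N)$ agrees with the polynomial ring on the two generators in degrees up to $2n-1$. Poincar\'e duality gives the remaining groups. Since the odd ones vanish, $H^*(N)/(u)$ is the even cohomology of $S(\tau)$, so the two classes generate.

The Borel construction of $C_m$ is a circle bundle over $N\times B\TT$ with Euler class $\pm(mt-u)$. This class is not a zero divisor, so the last statement follows from the Gysin sequence.
\end{proof}

\subsection{The universal cover of the free loop space}

Put $\hol(\gamma)=\Pi_\gamma^{-1}\in U(1)$. Since $x$ generates $H^2(M)$, the map $\hol:\Lambda\to U(1)$ is an isomorphism on fundamental groups. The universal cover of $\Lambda$ is therefore
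\[
\tL=\{(\gamma,\theta)\in\Lambda\times\RR\mid\hol(\gamma)=e^{2\pi i\theta}\}.
\]
The group $\TT$ acts on the first coordinate. The constant loops lift to the manifolds $M_j=M\times\{j\}$ for $j\in\ZZ$.

Given $(\gamma,\theta)$, the sections $s\mapsto e^{2\pi i\theta s}\Pi_{\gamma|[0,s]}a$ of $\gamma^*L$, for $a\in L_{\gamma(0)}$, are periodic. They form a line bundle over $\tL$ on which $\TT$ acts by rotation. Let
\[
y\in H^2_\TT(\tL)
\]
be its Chern class. Let $\sigma$ denote pullback along the deck transformation $(\gamma,\theta)\mapsto(\gamma,\theta-1)$. Directly from the definition we have
\[
\sigma y=y-t,\qquad y|_{M_j}=x+jt.
\]
The image of $y$ in ordinary cohomology is the pullback of $x$ under evaluation at $0$.

Let $\psi_m$ be the $m$-fold iteration of loops, lifted by $\psi_m(\gamma,\theta)=(\gamma^m,m\theta)$. It is equivariant if we let $r\in\TT$ act on the source as $mr$. It pulls our line bundle back to itself, with the action changed in the same way.

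\begin{lemma}
\label{lemma:sheets}
The preimage of $\Lambda^{\leq1}\setminus C_1$ in $\tL$ is a disjoint union of relatively open sets $K_j\supset M_j$, which are permuted by the deck transformations. The lifts $C_{1,j}$ of $C_1$ can be numbered so that the two negative directions at $C_{1,j}$ lead into $K_j$ and $K_{j+1}$. Some neighborhood of $C_{1,j}$ meets no other $K_i$.
\end{lemma}

\begin{proof}
The gradient flow deforms $\Lambda^{\leq1}\setminus C_1$ into $\Lambda^{<1}\simeq M$, so the cover is trivial over this set. By the Morse--Bott lemma, $C_1$ has a neighborhood in $\Lambda^{\leq1}$ of the form $\{|X^+|\leq|X^-|\}$, where $X^-$ lies in the trivial line bundle $\xi_1$. The complement of $C_1$ in it has two components. So each lift of $C_1$ is adjacent to two sets $K_i$ and $K_{i'}$. The preimage of $\Lambda^{<2}$ is connected, since $\tL$ is connected and $d_m>1$ for $m\geq2$. This forces $|i-i'|=1$.
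\end{proof}

We put $C_{m,0}=\psi_m(C_{1,0})$, and let $C_{m,j}$ be its translate by $\theta\mapsto\theta+j$. Define classes in $H^2(N)=H^2_\TT(C_{1,0})$ by
\[
y_1=y|_{C_{1,0}},\qquad y_2=y_1-u.
\]
They generate $H^*(N)$ by lemma \ref{lemma:N}, and we have
\begin{equation}
\label{eq:restriction}
y|_{C_{m,j}}=y_1+jt\in H^*(N)[t]/(mt-u).
\end{equation}

\section{Splitting off the Thom classes}
\label{sec:Thom}

In this section we extend the Thom classes of the negative bundles to the whole loop space, and express all of them in terms of the first one.

\subsection{Cohomology with finite supports}

Let $B$ be the equivariant local system on $\Lambda$ whose stalk at $\gamma$ is the group of finitely supported integer functions on the fiber of $\tL$ over $\gamma$. Put
\[
\FF_m=H^*_\TT(\Lambda,\Lambda^{<m};B),\qquad\GG_m=H^*_\TT(\Lambda^{<m+1},\Lambda^{<m};B).
\]
The local system of all integer functions computes $H^*_\TT(\tL)$. So pointwise multiplication makes $\FF_m$ and $\GG_m$ into modules over this ring. The operator $\sigma$ acts on them, and preserves the products. By the Thom isomorphism,
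\[
\GG_m\cong\bigoplus_{j\in\ZZ}H_\TT^{*-d_m}(C_{m,j}).
\]
We call these summands \emph{sheets}. A class in $H^*_\TT(\tL)$ acts on each sheet through its restriction, and $\sigma$ moves sheet $j$ to sheet $j+1$.

We write $\FF'_m$ and $\GG'_m$ for the groups which we obtain by letting $r\in\TT$ act as $3r$.

\begin{lemma}
\label{lemma:exact}
The group $\FF_m$ vanishes in degrees below $d_m$, and the sequence
\[
0\to\FF_{m+1}\to\FF_m\to\GG_m\to0
\]
is exact. Multiplication by $t$, or by a non-zero integer, is injective on $\FF_1$. The same holds for the primed groups.
\end{lemma}

\begin{proof}
By lemma \ref{lemma:N}, the groups $\GG_m$ and $\GG'_m$ are concentrated in odd degrees $\geq d_m$. Since $d_m$ tends to infinity, the same is true for $\FF_m$ and $\FF'_m$. So all connecting maps vanish.

We have $\Omega M\simeq S^1\times\Omega S^{2n+1}$, and $H^*(S^1;B)$ is a single copy of $\ZZ$ in degree one. Hence $H^*(\Omega M,*;B)$ is free abelian and concentrated in odd degrees. The Serre spectral sequence of the evaluation map $(\Lambda,M)\to M$ collapses, so $H^*(\Lambda,M;B)$ has the same two properties. For either action, the spectral sequence of the Borel construction then collapses as well. Thus $\FF_1$ and $\FF_1'$ have filtrations, finite in each degree, with associated graded module $H^*(\Lambda,M;B)[t]$. This proves the injectivity.
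\end{proof}

We regard $\FF_m$ as a submodule of $\FF_1$. By the lemma there is a unique class
\[
U_m\in\FF_m
\]
of degree $d_m$ whose image in $\GG_m$ is the Thom class on sheet $0$. Let $\mathbf 1_j\in H^0_\TT(M;B)$ be the characteristic function of $M_j$, and let $\delta$ be the coboundary of the pair $(\Lambda,M)$. By lemma \ref{lemma:sheets} we can orient $\xi_1$ so that
\begin{equation}
\label{eq:U1}
U_1-\sigma U_1=\delta\mathbf 1_1.
\end{equation}

\subsection{A product formula}

The class $y^{n+1}$ maps to zero in ordinary cohomology. By the Gysin sequence, there is a class $g_0\in H_\TT^{2n}(\tL)$ with $tg_0=y^{n+1}$. Put $g_j=\sigma^jg_0$, so that
\[
tg_j=(y-jt)^{n+1}.
\]
Since $H^*(M)[t]$ has no $t$-torsion, $g_j$ vanishes on $M_j$. In particular (\ref{eq:U1}) gives $g_1U_1=g_1\sigma U_1$. Define
\[
Y_m=g_1g_2\cdots g_{m-1}U_1\in\FF_1.
\]
This class has degree $d_m$. Since $\sigma(g_0Y_m)=g_1\cdots g_m\sigma U_1$, we have
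\begin{equation}
\label{eq:recursion}
Y_{m+1}=g_mY_m=\sigma(g_0Y_m).
\end{equation}

The case $m=1$ gives the relations in $H^*(N)$. This ring is known from work on the volume of $M$, see \cite{Yang} and \cite{Reznikov}.

\begin{lemma}
\label{lemma:ring}
In $H^*(N)$ we have $y_1^{n+1}=y_2^{n+1}=0$ and $\sum_{i=0}^ny_1^iy_2^{n-i}=0$. If $b\in\QQ$ and $(y_1-bu)^{n+1}=0$ in $H^*(N;\QQ)$, then $0\leq b\leq1$.
\end{lemma}

\begin{proof}
In $\GG_1$, the class $g_1U_1$ lies in sheet $0$ and $\sigma(g_0U_1)$ lies in sheet $1$. They are equal, so both $g_0$ and $g_1$ vanish on $C_{1,0}$. This gives the first two relations. Since we may cancel $t$ in $\FF_1$, we have
\[
(g_0-g_1)U_1=\sum_{i=0}^ny^i(y-t)^{n-i}U_1.
\]
This gives the third.

It follows that $y_1^{n-1}y_2^n=-y_1^ny_2^{n-1}$, and that this class generates $H^{4n-2}(N)$. Put $a=1-b$, so that $y_1-bu=ay_1+by_2$. Then
\[
y_1^{n-2}(ay_1+by_2)^{n+1}=(n+1)ab^{n-1}\Big(\frac{na}2-b\Big)y_1^ny_2^{n-1}.
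\]
If this vanishes, then $b$ is $0$, $1$ or $n/(n+2)$.
\end{proof}

\begin{theorem}
\label{th:product}
For each $m\geq1$ there is a non-zero integer $\kappa_m$ such that
\[
\kappa_mt^{m-1}U_m=\prod_{j=1}^{m-1}(y-jt)^{n+1}\cdot U_1.
\]
\end{theorem}

\begin{proof}
We show that $Y_m=\kappa_mU_m$.

First we check that $Y_m\neq0$. Let $B_+\supset B$ be the local system of functions that vanish for all sufficiently negative $\theta$. The operator $1-\sigma$ is invertible on it. So $H^*(S^1;B_+)=0$, and the spectral sequences used in lemma \ref{lemma:exact} give $H^*_\TT(\Lambda;B_+)=0$. Hence
\[
\delta:H^*_\TT(M;B_+)\to H_\TT^{*+1}(\Lambda,M;B_+)
\]
is an isomorphism. By (\ref{eq:U1}), the image of $U_1$ corresponds to $\sum_{j\geq1}\mathbf 1_j$. So $t^{m-1}Y_m$ corresponds to a class whose restriction to $M_m$ is $\prod_{j=1}^{m-1}(x+(m-j)t)^{n+1}$. This is not zero.

Now assume inductively that $Y_m\in\FF_m$, which is true for $m=1$. For degree reasons, $Y_m$ is a finite sum $\sum a_j\sigma^jU_m$ with integer coefficients. Let $j_0\leq j_1$ be the smallest and the largest index with $a_j\neq0$. We read (\ref{eq:recursion}) in $\GG_m$. The class $g_mY_m$ lies in the sheets from $j_0$ to $j_1$, and $\sigma(g_0Y_m)$ lies in the sheets from $j_0+1$ to $j_1+1$. So rationally, $g_m$ vanishes on $C_{m,j_0}$ and $g_0$ vanishes on $C_{m,j_1}$. By (\ref{eq:restriction}) we obtain
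\[
\Big(y_1-\frac{m-j_0}mu\Big)^{n+1}=0,\qquad\Big(y_1+\frac{j_1}mu\Big)^{n+1}=0
\]
in $H^*(N;\QQ)$. Lemma \ref{lemma:ring} gives $j_0\geq0$ and $j_1\leq0$. Thus $j_0=j_1=0$, and $Y_m=\kappa_mU_m$.

Finally, (\ref{eq:recursion}) now says that the image of $Y_{m+1}$ in $\GG_m$ lies both in sheet $0$ and in sheet $1$. So it is zero, and $Y_{m+1}\in\FF_{m+1}$.
\end{proof}

\section{The iteration map and the Pontryagin classes}
\label{sec:Pontryagin}

The tangent bundle does not appear in theorem \ref{th:product}. It comes in when we restrict to the fixed points of $\ZZ/3\subset\TT$. In this section $m=3^r$ with $r\geq1$, and $\ell=m/3$. Put
\[
J=\{j\mid0<j<m,\ 3\nmid j\},\qquad J^-=\{j\in J\mid j<m/2\}.
\]
By proposition \ref{prop:W}, the complement of $(\xi_m)^{\ZZ/3}$ in $\xi_m$ is $\bigoplus_{j\in J^-}W\otimes\chi^j$. Let $e\in H^*_\TT(C_m)$ be its Euler class.

\begin{lemma}
\label{lemma:Euler}
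There are coprime integers $\kappa,\kappa'$ such that in $H^*_\TT(C_m)$
\[
\kappa\,t^{m-\ell}e=\kappa'\prod_{j\in J}(y_1-jt)^{n+1}.
\]
\end{lemma}

\begin{proof}
We have two maps from $\FF_1$ to $\FF_1'$. The first one is restriction along the homomorphism $r\mapsto3r$. It sends $t$ to $3t$, and we call the images of $y$ and $U_i$ under it $y'$ and $U_i'$. The second one is induced by $\psi=\psi_3$. It is defined because $\psi$ is injective on the fibers of $\tL$, and so preserves finite supports. It satisfies $\psi^*t=t$, $\psi^*y=y'$ and $\psi^*\sigma^3=\sigma\psi^*$, and it maps $\FF_m$ to $\FF'_\ell$.

By (\ref{eq:U1}) we have
\[
(1-\sigma)\psi^*U_1=\psi^*\delta(\mathbf 1_1+\mathbf 1_2+\mathbf 1_3)=\delta\mathbf 1_1=(1-\sigma)U_1'.
\]
The degree one part of $\FF_1'$ is free over $\ZZ[\sigma,\sigma^{-1}]$, so $\psi^*U_1=U_1'$. Now apply $\psi^*$ to theorem \ref{th:product} for $m$, and apply the restriction map to the same theorem for $\ell$. Together, the two equations give
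\[
\kappa_mt^{m-1}\psi^*U_m=\kappa_\ell(3t)^{\ell-1}\prod_{j\in J}(y'-jt)^{n+1}\cdot U_\ell'.
\]
By lemma \ref{lemma:exact} this holds in $\FF_\ell'$, and we may cancel $t^{\ell-1}$ and the greatest common divisor of $\kappa_m$ and $3^{\ell-1}\kappa_\ell$.

We then pass to sheet $0$ of $\GG_\ell'$. The map $\psi$ identifies $C_{\ell,0}$, with the changed action, with $C_{m,0}$. It identifies $\xi_\ell$ with $(\xi_m)^{\ZZ/3}$, compatibly with the maps (\ref{eq:handle}). So the Thom class of $\xi_m$ pulls back to $\pm e$ times the Thom class of $\xi_\ell$, and the lemma follows.
\end{proof}

Both sides of this equation are torsion classes. To extract information from them, we need an elementary fact. Put $s_j=j-m/2\in\ZZ/m^2$. These elements are units for $j\in J$, and $s_{m-j}=-s_j$.

\begin{lemma}
\label{lemma:sum}
For $k\geq1$, the sum $\zeta_k=\sum_{j\in J^-}s_j^{-2k}$ is not divisible by $3^r$.
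\end{lemma}

\begin{proof}
Modulo $m$, the elements $s_j^{-1}$ for $j\in J^-$ represent the group $(\ZZ/m)^\times/\{\pm1\}$. This group is cyclic of order $\ell$, generated by $4$. With $g=4^{2k}$ we get
\[
\zeta_k\equiv\sum_{i=0}^{\ell-1}g^i=\prod_{i=0}^{r-2}\big(1+g^{3^i}+g^{2\cdot3^i}\big)\pmod m.
\]
Each of the $r-1$ factors is congruent to $3$ modulo $9$.
\end{proof}

\begin{theorem}
\label{th:Pontryagin}
The total Pontryagin class of $M$ is $(1+x^2)^{n+1}$.
\end{theorem}

\begin{proof}
We invert $2$, and put $z=y_1-u/2=y_2+u/2$. By lemmas \ref{lemma:N} and \ref{lemma:ring}, the relations in $H^{2n}(N)$ are the multiples of $\sum y_1^iy_2^{n-i}$. As a polynomial in $z$ and $u$ this is even in $u$, so it lies in the ideal $(z^n,u^2)$. So does every monomial of higher degree. We therefore have a ring homomorphism
\[
H^*(N)[\tfrac12]\to R=\ZZ[\tfrac12][z,u]/(z^n,u^2).
\]

Consider the polynomial
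\[
Q(s)=\sum_{i=0}^{2n}c_i(W)(s+u/2)^{2n-i}.
\]
Since $\overline W\cong W\otimes\chi$, we have $Q(-s)=Q(s)$. So $Q(s)=s^{2n}q(s^{-2})$, where $q(X)=\sum q_kX^k$ with $q_0=1$ and $q_k\in H^{4k}(N)[\frac12]$. By proposition \ref{prop:W}, the pullback of $q_k$ to $S(\tau)$ is $(-1)^k\pr^*p_k(M)$. In $R[X]$ we can write
\[
D(X)=q(X)(1-z^2X)^{-(n+1)}=1+\sum_{k\geq1}(a_kz^{2k}+b_kz^{2k-1}u)X^k
\]
with $a_k,b_k\in\ZZ[\frac12]$. These numbers do not depend on $r$.

We claim that $a_k=0$ whenever $2k<n$. If not, let $k$ be the smallest index with $a_k\neq0$. We map $H^*_\TT(C_m)$ to the ring $(\ZZ/m^2)[z]/(z^{2k+1})$ by $t\mapsto1$ and $u\mapsto m$. The Euler class of $W\otimes\chi^j$ is $Q(jt-u/2)$, and it maps to $s_j^{2n}q(s_j^{-2})$. The product $(y_1-jt)(y_1-(m-j)t)$ maps to $z^2-s_j^2$. So lemma \ref{lemma:Euler} becomes
\[
\kappa\prod_{j\in J^-}D(s_j^{-2})=\pm\kappa'\prod_{j\in J^-}s_j^2.
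\]
Putting $z=0$, we see that $3$ divides either both or neither of $\kappa$ and $\kappa'$. They are coprime, so $\kappa$ is a unit. Thus $\prod D(s_j^{-2})$ is a constant polynomial in $z$.

On the other hand, $D(s_j^{-2})-1$ is the sum of $a_ks_j^{-2k}z^{2k}$ and of $m$ times an odd polynomial in $z$. The product of any two such expressions is zero in our ring. So the coefficient of $z^{2k}$ in $\prod D(s_j^{-2})$ is $a_k\zeta_k$, and we conclude that
\[
a_k\zeta_k\equiv0\pmod{3^{2r}}.
\]
By lemma \ref{lemma:sum}, $a_k$ is divisible by $3^{r+1}$. This holds for every $r$, so $a_k=0$, and the claim is proved.

On $S(\tau)$ we have $u=0$ and $z=\pr^*x$, and $\pr^*$ is injective in degrees below $2n$. So the claim says that $p_k(M)=\binom{n+1}kx^{2k}$ for $2k<n$. If $n$ is even, there is one more class $p_{n/2}(M)$. It occurs with a non-zero coefficient in the signature formula, so it is determined by the others, and it also agrees with the class of $\CP^n$.
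\end{proof}

\section{A sphere of short loops}
\label{sec:short}

We turn to the second condition in corollary \ref{cor:criterion}. Fix a point $o\in M$. Let $S=S(T_oM)$, considered as the equator of $\widehat S=S(T_oM\oplus\RR)\cong S^{2n}$. We write $\bar\gamma$ for the reverse of a loop $\gamma$, so that $\bar\gamma_v=\gamma_{-v}$. The involution $(\gamma,\theta)\mapsto(\bar\gamma,1-\theta)$ of $\tL$ interchanges $K_0$ and $K_1$, so it preserves $C_{1,0}$.

\subsection{Construction}

We first complete the negative bundle of the geodesics through $o$ to a closed family of loops. It takes the place of the first Bott--Samelson cycle, which \cite{BO} obtains from the isometry group.

\begin{lemma}
\label{lemma:family}
There is a continuous family $\Gamma_w$, $w\in\widehat S$, of constant speed loops based at $o$, with the following properties.
\begin{enumerate}
\item $\Gamma_{-w}=\overline{\Gamma}_w$ for all $w$, and $\Gamma_v=\gamma_v$ for $v\in S$. The other loops have length less than $1$.
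\item The midpoint map $\mu(w)=\Gamma_w(1/2)$ is smooth near $S$. At $v\in S$, its derivative projects onto the orthogonal complement of $\gamma_v'(1/2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By lemma \ref{lemma:index} there is a real unit eigenfield $X_v\in\DD(v)$ with negative eigenvalue, unique up to sign. For small $|r|$ we assign the loop $\exp(rX_v)$ to the point $(v\cos r,\sin r)$. Its energy is less than $1$ if $r\neq0$. We choose the sign so that its lift near $C_{1,0}$ lies in $K_1$ for $r>0$. Then reversal takes $X_v$ to $-X_{-v}$. So we have an equivariant family on a band around $S$.

Consider the based loops of energy at most $E_0$, where $E_0<1$ is a regular value. At each critical point, index plus nullity is at most $1$, by lemma \ref{lemma:index} and the Morse index theorem. Perturb the energy to a Morse function on the usual finite dimensional model (\cite{Milnor}, \S 16). All indices are at most $1$, so this space has the homotopy type of a graph. Any map from $S\cong S^{2n-1}$ to it is null homotopic. We can therefore extend the family over the upper cap, and by reversal over the lower cap. Finally we reparametrize with constant speed, which is a continuous operation \cite{Anosov}. This proves 1.

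For 2, consider the $2n$-dimensional space spanned by $X_v$ and the normal Jacobi fields vanishing at $0$. We have to show that evaluation at $1/2$ maps it onto the normal space. This is clear unless $1/2$ is conjugate to $0$. In that case it is the only conjugate time in $(0,1)$, and its multiplicity is one. By periodicity, the times conjugate to $1$ are the same. So $I\geq0$ on fields which vanish at $0$, $1/2$ and $1$. In our space $I$ is negative except on the Jacobi fields. Hence the kernel of the evaluation consists of Jacobi fields, and has dimension one.
\end{proof}

Lift the family to $(\Gamma_w,\theta(w))\in\tL$, with the equator in $C_{1,0}$. Then $\theta(-w)=1-\theta(w)$. Choose $a_0\in\Sigma$ over $o$, and define a lift of $\mu$ by
\[
F:\widehat S\to\Sigma,\qquad F(w)=e^{\pi i\theta(w)}\,\Pi_{\Gamma_w|[0,1/2]}\,a_0.
\]
Since $\Pi_{\Gamma_w}=e^{-2\pi i\theta(w)}$, we find that $F(-w)=-F(w)$.

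\subsection{Removing the coincidences}

Put
\[
Z=\{(v,w)\in S\times\widehat S\mid\mu(v)=\mu(w)\},
\]
and let $\Delta\subset Z$ be the set where $w=v$. On $Z$ we have $F(w)=\Phi F(v)$, where $\Phi=\Phi(F(v),F(w))\in U(1)$. The involution $(v,w)\mapsto(-v,-w)$ preserves $Z$, $\Delta$ and $\Phi$.

\begin{lemma}
\label{lemma:phase}
There is an invariant continuous function $b:S\times\widehat S\to\RR$ such that on $Z$, the equation $\Phi e^{2\pi ib}=1$ holds exactly at the points of $\Delta$.
\end{lemma}

\begin{proof}
By lemma \ref{lemma:sheets}, the preimage of $\Lambda^{\leq1}$ in $\tL$ carries a continuous function $\rho$ which equals $j$ on $C_{1,j}$, maps $K_j$ into $(j-1,j)$, and satisfies $\rho(\gamma,\theta+1)=\rho(\gamma,\theta)+1$. On $K_1$ we can for instance use the distance to $C_{1,0}$ divided by the sum of the distances to $C_{1,0}$ and $C_{1,1}$. The difference $f=\theta-\rho$ descends to $\Lambda^{\leq1}$, and
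\[
\hol(\gamma)=e^{2\pi if(\gamma)}\quad\text{if and only if}\quad\gamma\in C_1.
\]

For $(v,w)\in Z$, let $\alpha$ be the loop which runs through the first half of $\Gamma_w$ and then the second half of $\gamma_v$. It lies in $\Lambda^{\leq1}$, and it lies in $C_1$ exactly when $w=v$. If we transport the equation $F(w)=\Phi F(v)$ along the second half of $\gamma_v$, we get
\[
\Phi=e^{\pi i(\theta(v)+\theta(w))}\hol(\alpha)^{-1}.
\]
So the function $b_1=f(\alpha)-(\theta(v)+\theta(w))/2$ on $Z$ vanishes on $\Delta$, and $\Phi e^{2\pi ib_1}\neq1$ outside $\Delta$. Its composite $b_2$ with the involution has the same properties.

It remains to make the function invariant. On $Z\setminus\Delta$, write $\Phi e^{2\pi ib_k}=e^{2\pi ir_k}$ with $0<r_k<1$ for $k=1,2$. The function $(r_1-b_1)-(r_2-b_2)$ is continuous and integer valued, and the involution changes its sign. Let $b$ be $b_1$ where it is positive, $b_2$ where it is negative, and $(b_1+b_2)/2$ where it is zero. In the last case $\Phi e^{2\pi ib}=e^{\pi i(r_1+r_2)}\neq1$. Put $b=0$ on $\Delta$. Then $b$ is invariant and continuous on $Z$. We extend it to $S\times\widehat S$ and average.
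\end{proof}

\begin{theorem}
\label{th:Kervaire}
The midpoint map induces a map $\mu:\RP^{2n-2}\subset S/\{\pm1\}\to M$ such that $\mu^*x$ is non-zero modulo $2$ and $\mu^*\nn(h)=0$.
\end{theorem}

\begin{proof}
Since $F$ is odd, $\mu^*L\cong\lambda\otimes\CC$. This gives the first statement. The map $F$ also induces a lift $S/\{\pm1\}\to P$ of $\mu$. Let $V$ be the pullback of $TP$ along this lift. By lemma \ref{lemma:Atiyah} it suffices to show that $\omega:S^V\to S((2n+2)\lambda)$ is fiber homotopic to a linear map over $\RP^{2n-2}$. Until the last step we work over $S/\{\pm1\}=\RP^{2n-1}$.

Let $H$ be the bundle with fibers $T_v\widehat S$. Then $H\oplus\epsilon=(2n+1)\lambda$ and $S^H=(S\times\widehat S)/\{\pm1\}$, with zero section $w=v$. Consider the fiberwise map
\[
G:S^H\to S^V,\qquad G(v,w)=c(F(v),F(w)).
\]
The composite $\omega G$ is fiber homotopic to the map given by $w\mapsto\tilde hF(w)$. By obstruction theory, any two odd maps $S^{2n}\to S^{2n+1}$ are homotopic through odd maps. Hence
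\begin{equation}
\label{eq:inclusion}
\omega G\simeq\text{the inclusion }S((2n+1)\lambda)\subset S((2n+2)\lambda).
\end{equation}
The group $H^{2n+1}(S^V;\ZZ/2)$ is generated by the Thom class. A linear injection of $H$ with a line bundle as cokernel pulls the Thom class back to $w_1$ of the cokernel times the Thom class of $H$. So (\ref{eq:inclusion}) shows that
\begin{equation}
\label{eq:nonzero}
G^*\neq0\quad\text{on }H^{2n+1}(S^V;\ZZ/2).
\end{equation}

Next we deform $G$ to a linear map. In (\ref{eq:collapse}) we replace $\Phi$ by $\Phi e^{2\pi isb}$ for $0\leq s\leq1$, with $b$ from lemma \ref{lemma:phase}. We end with a map $G_1$ for which the preimage of the zero section is the zero section. The fiber homotopy class of such a map is determined by its germ along the zero section, and the germ may be deformed as long as no other zeros appear.

We have $V=\nu'\oplus\lambda\oplus\epsilon$. Here $\nu'$ is the normal space of $\gamma_v$ at time $1/2$, the line $\lambda$ is spanned by $\gamma_v'(1/2)$, and $\epsilon$ is the vertical direction in $\Sigma$. By lemma \ref{lemma:family}, the $\nu'$-component of $G_1$ is a fiberwise submersion near zero. Let $\beta\subset H$ be the kernel of its derivative, which is a line bundle. By the implicit function theorem, there are fiberwise coordinates $(a,r)\in\nu'\oplus\beta\cong H$ near zero, tangent to the identity, in which $G_1(a,r)=(a,k(a,r))$. Through the maps $(a,k(sa,r))$ we deform this germ to $(a,k(0,r))$. So $G$ is determined by the identity of $\nu'$ and a fiberwise map
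\[
k_0:S(\beta)\to S(\lambda\oplus\epsilon).
\]

If $\beta\cong\lambda$, then $k_0$ is the same as a map $S\to S^1$. All such maps are homotopic, so we can make $k_0$ linear. If $\beta$ is trivial, then $k_0$ is a pair of sections of $S(\lambda\oplus\epsilon)$. A section is a map $g:S\to U(1)$ with $g(-v)=\overline{g(v)}$. By taking a logarithm, we can deform it to one of the constant sections $\pm1$. If the two constants were equal, $G$ would factor up to homotopy through a section, in contradiction to (\ref{eq:nonzero}). So they are opposite, and again $k_0$ is linear.

Thus $G$ is fiber homotopic to a linear injection $H\to V$. By (\ref{eq:nonzero}) the cokernel is $\lambda$. We use the resulting isomorphism $V\cong H\oplus\lambda$ to consider $\omega$ as a self equivalence of $S((2n+2)\lambda)$. By (\ref{eq:inclusion}) and homotopy extension, we may assume that it is the identity on $S((2n+1)\lambda)$.

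Now $\omega$ is a family of self maps $\omega_v$ of $S^{2n+1}$, for $v\in S$. They have degree $\pm1$, they fix the equator, and $\omega_{-v}(-a)=-\omega_v(a)$. Restriction to the upper hemisphere identifies families with the last two properties with arbitrary maps from $S$ to the space of extensions $D^{2n+1}\to S^{2n+1}$ of the inclusion of the equator. On $S^{2n-2}\subset S$, such a map is homotopic to a constant. So over $\RP^{2n-2}$ we may assume that $\omega_v$ is one fixed odd map. The components of the space of extensions are indexed by $\ZZ$, and the degree of the odd map changes by $2$ from each component to the next. Since our degree is $\pm1$, we are in the component of the identity or in that of the reflection in the equator. Both maps are linear.
\end{proof}

\section{The main theorem and earlier results}
\label{sec:main}

\begin{theorem}
\label{th:main}
Let $M$ be a Zoll manifold which is homotopy equivalent to $\CP^n$. Then $M$ is homeomorphic to $\CP^n$. It is PL homeomorphic to $\CP^n$ if $n\neq2$, and diffeomorphic to $\CP^3$ if $n=3$.
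\end{theorem}

\begin{proof}
The case $n=1$ is clear, and the case $n=2$ follows from Freedman's theorem \cite{Freedman}. For $n\geq3$, theorems \ref{th:Pontryagin} and \ref{th:Kervaire} verify the assumptions of corollary \ref{cor:criterion}. Smoothings of a PL manifold are classified by maps to $PL/O$ \cite{HM}. This space is $6$-connected, so the smoothing of $\CP^3$ is unique.
\end{proof}

The homotopy groups of $PL/O$ are finite. So for each $n\geq3$, only finitely many of the smooth manifolds homotopy equivalent to $\CP^n$ carry a Zoll metric.

\begin{corollary}
An SC-manifold whose dimension is not divisible by four is homeomorphic to a compact symmetric space of rank one. An SC-manifold of dimension six is diffeomorphic to $S^6$, $\RP^6$ or $\CP^3$.
\end{corollary}

\begin{proof}
By the Bott--Samelson theorem (\cite{Besse}, 7.23), an SC-manifold of such a dimension is a homotopy sphere, or diffeomorphic to a real projective space, or homotopy equivalent to a complex projective space. Now use the Poincar\'e conjecture, the fact that there are no exotic $6$-spheres, and theorem \ref{th:main}.
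\end{proof}

\begin{remark}
Section \ref{sec:short} cannot be left out. For $n=4$ and $n=8$ there are smooth manifolds which are tangentially homotopy equivalent to $\CP^n$, but not homeomorphic to it \cite{Kasilingam}.
\end{remark}

\begin{remark}
Most earlier work concerns Blaschke manifolds, where the injectivity radius equals the diameter. The survey \cite{McKay} describes what was obtained by topological methods, and the preprint \cite{OpenAI} presents a proof that all of them are symmetric. The topological arguments rest on the fact that the exponential map fibers a tangent sphere over the cut locus. A Zoll metric does not come with such a fibration.
\end{remark}

\begin{remark}
If one only asks that the geodesics through a single point are simply closed of the same length, then the Pontryagin classes are in general not determined. Tang and Zhang \cite{TZ}, building on work of B\'erard-Bergery, show that every Eells--Kuiper quaternionic plane has such a metric. Our proof of theorem \ref{th:Pontryagin} uses the circle action on all of $S(\tau)$.
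\end{remark}

\begin{remark}
If the model is $\HP^n$ or the Cayley plane, there is a similar description of the negative bundles. But the free loop space is simply connected, so there are no sheets to compare. We do not know a substitute for theorem \ref{th:product} in these cases.
\end{remark}

\end{document}
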